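\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}{Example}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{Im}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title[Hofer--Lipschitz quasimorphisms]{Seiberg--Witten spectral invariants and Hofer--Lipschitz quasimorphisms for surfaces of positive genus}
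\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian diffeomorphism group of every closed surface carries a nonzero homogeneous quasimorphism which is Lipschitz in Hofer's metric. This was previously known only for the sphere. In genus at least two, the quasimorphism is built from Seiberg--Witten spectral invariants, and its value on a commutator of symplectomorphisms recovers the cup product of their fluxes. It follows that this cup product is a sharp lower bound for the Hofer norm of the commutator. For the torus we construct a continuum of linearly independent examples, whose differences are also $C^0$--continuous.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper extends the Entov--Polterovich theorem on Calabi quasimorphisms from the sphere to all closed surfaces. For a Hamiltonian $H$ on a surface $(\Sigma,\omega)$, write $\phi^1_H$ for its time-one map and put $\langle H\rangle=\int_0^1\int_\Sigma H_t\,\omega\,dt$.

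\begin{thm}[Existence of Hofer--Lipschitz quasimorphisms]\label{thm:main}
Let $\Sigma$ be a closed connected surface of genus $G\ge1$, with an area form $\omega$ of total area $1$. There is a homogeneous quasimorphism $\mu:\Ham(\Sigma,\omega)\to\bR$ with the following properties.
\begin{enumerate}
\item (Stability) If $\langle H\rangle=\langle K\rangle=0$, then
\[
\int_0^1\min(H_t-K_t)\,dt\le\mu(\phi^1_H)-\mu(\phi^1_K)\le\int_0^1\max(H_t-K_t)\,dt .
\]
\item (Calabi) If $H$ is supported in an embedded disk, then $\mu(\phi^1_H)=-\langle H\rangle$.
\end{enumerate}
In particular, $\mu$ is nonzero and is $1$--Lipschitz in Hofer's metric.
\end{thm}

Every Hamiltonian diffeomorphism is a product of commutators \cite{Banyaga}. A homogeneous quasimorphism of defect $D$ is at most $2kD$ in absolute value on a product of $k$ commutators, so the theorem gives a lower bound on commutator length which survives large perturbations.

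\begin{cor}[Distance to products of commutators]\label{cor:comm}
There is a constant $C$, depending only on $\Sigma$, such that for every $H$ supported in a disk, the Hofer distance from $\phi^1_H$ to the set of products of $k$ commutators in $\Ham(\Sigma,\omega)$ is at least $|\langle H\rangle|-Ck$.
\end{cor}

The existence question answered by Theorem~\ref{thm:main} goes back to the work of Entov--Polterovich \cite{EP03}, who constructed a stable quasimorphism for $S^2$. Their method requires a field summand in quantum homology \cite{EP08}, and a surface of positive genus has none; see \cite{EntovICM} for a survey. Many other quasimorphisms on surfaces are known. Gambaudo--Ghys \cite{GG} found infinitely many in every genus, and Py \cite{Py1,Py2} found examples in positive genus with the Calabi property. Khanevsky \cite{Khanevsky} showed that many of the standard constructions are discontinuous in Hofer's metric, and noted that the known exceptions all come from the sphere. Since then, further stable quasimorphisms on the sphere have been found \cite{CGHMSS,PS}. In positive genus, Mak--Trifa \cite{MT} obtained a quasimorphism property for maps supported in a disk. To our knowledge, no nonzero Hofer-continuous homogeneous quasimorphism was known on the full Hamiltonian group of any closed surface of positive genus.

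\subsection*{The commutator formula and the torus family}

Theorem~\ref{thm:main} follows from two more precise results. Let $\Symp_0(\Sigma,\omega)$ be the identity component of the symplectomorphism group. For $G\ge2$ it has a flux homomorphism to $H^1(\Sigma;\bR)$ whose kernel is $\Ham(\Sigma,\omega)$. We write $p\cdot q=\int_\Sigma p\wedge q$ for the cup product, and $[\phi,\psi]=\phi\psi\phi^{-1}\psi^{-1}$.

\begin{thm}[The commutator formula]\label{thm:higher}
Suppose $G\ge2$. There are a stable homogeneous quasimorphism $\mu$ on $\Ham(\Sigma,\omega)$ and a constant $C$ such that
\begin{equation}\label{eq:formula}
\big|\mu([\phi,\psi])+\Flux(\phi)\cdot\Flux(\psi)\big|\le C
\end{equation}
for all $\phi,\psi\in\Symp_0(\Sigma,\omega)$. Moreover, $\mu(\phi^1_H)=-\langle H\rangle$ whenever $H$ is supported in an embedded disk or annulus.
\end{thm}

\begin{cor}\label{cor:flux}
Suppose $G\ge2$. For all $\phi,\psi\in\Symp_0(\Sigma,\omega)$, the Hofer norm of their commutator satisfies
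\[
\big\|[\phi,\psi]\big\|\ge|\Flux(\phi)\cdot\Flux(\psi)|.
\]
The inequality fails if the right side is multiplied by any constant greater than $1$.
\end{cor}

Kawasaki--Kimura--Matsushita--Mimura \cite{KKMM} proved that the cup product vanishes when $\phi$ and $\psi$ commute. Corollary~\ref{cor:flux} is a sharp quantitative form of their theorem. Translations show that it has no analogue on the torus. There we prove the following instead.

\begin{thm}[The torus family]\label{thm:torus}
For every $b\in(0,1]$ there is a stable homogeneous quasimorphism $\mu_b$ on $\Ham(T^2,\omega)$, of defect at most $2b$, such that $\mu_b(\phi^1_H)=-\langle H\rangle$ whenever $H$ is supported in a disk of area less than $b$. The $\mu_b$ are linearly independent, and each difference $\mu_b-\mu_1$ is continuous in the $C^0$ topology.
\end{thm}

\begin{exe}\label{ex:radial}
Identify a disk in $T^2$ with a round disk in $\mathbb{C}$ by an area-preserving map, and let $H=h(\pi|z|^2)$ be supported in its interior. We will see that
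\[
\mu_b(\phi^1_H)=b\sum_{j\ge1}h(jb)-\int_0^\infty h(s)\,ds .
\]
Thus $\mu_b$ records the error in a Riemann sum of mesh $b$ for the Calabi invariant.
\end{exe}

\begin{rem}
We do not know whether the Hofer--Lipschitz quasimorphisms form an infinite-dimensional space when $G\ge2$. Both of our constructions take a limit along an ultrafilter, and we do not prove independence of this choice.
\end{rem}

\subsection{Ideas of the proofs}

\subsubsection{Seiberg--Witten spectral invariants and the basic idea}

Our starting point is the method of Cristofaro-Gardiner--Prasad--Zhang \cite{CPZ}, which builds on work of Taubes \cite{TaubesW} and Lee--Taubes \cite{LT}. They perturb the Seiberg--Witten equations on a mapping torus by $r$ times its canonical two-form, in a monotone spin-c structure, and take min-max values of the Chern--Simons--Dirac functional. At finite $r$ these numbers can be estimated by gauge theory. After division by $r$, they converge to symplectic actions as $r\to\infty$. In \cite{CPZ} this yields a Weyl law for periodic Floer homology, and from it the smooth closing lemma.

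We use the same two regimes. At finite $r$ we prove that the min-max value of a suitable class is additive under concatenation of isotopies, up to an error $O(r)$ which does not depend on the isotopies. In the limit $r\to\infty$ we gain stability, and independence of the isotopy.

\subsubsection{Challenges and comparisons with previous works}

The first difficulty is the choice of class. In \cite{CPZ} the degree is large, so that all of the Floer homology comes from the torus of reducible solutions. The cohomology ring of a torus has nilpotent elements, which obstruct the argument of \cite{EP03}. We work instead in degree $2G-2$, the largest degree in which the unperturbed Floer homology of $S^1\times\Sigma$ is nonzero. We show that the Floer ring in this degree has a field summand. The reason is that a product of two surfaces of genus at least two has a nonzero Seiberg--Witten invariant. For the ring structure in the unperturbed setting, see Mu\~noz--Wang \cite{MW}.

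The second difficulty is uniformity, since the constants in the usual estimates depend on derivatives of the Hamiltonians. We place the Hamiltonians on flat strips in the base of a cobordism. Over a strip the equations are exactly a gradient flow and contribute no error. Away from the strips they do not involve the Hamiltonians.

Third, the derivative of a min-max value contains a contribution from a background curvature, which has no sign. The same contribution appears in degree $0$, and we cancel it by subtracting the two min-max values.

\subsubsection{The rest of the proofs}

Formula \eqref{eq:formula} comes from a flat bundle over a punctured torus. Fibrations over surfaces were used to study commutators by Entov \cite{EntovCL}, and our formula is a relative form of Taubes' inequality $K\cdot[\omega]\ge0$ \cite{TaubesC}. The Calabi property follows by writing a shear of an annulus as a commutator. This runs in the opposite direction to the argument of \cite{KKMM}, where Py's quasimorphism is evaluated on such commutators.

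For the torus we lift to the plane, cut off in a large disk, and apply the link quasimorphisms of \cite{CGHMSS}. In the Weyl laws of \cite{CPZ,CGHMSS} the degree tends to infinity on a fixed surface, and the defect disappears in the limit. We let the degree and the area grow at the same rate. Large covers are used in a related way in Viterbo's homogenization \cite{Viterbo}.

\section{Preliminaries}

\subsection{Hamiltonians and quasimorphisms}

Our sign convention is $\omega(X_H,\cdot)=dH_t$. We reparametrize time so that Hamiltonians vanish near $t=0$ and $t=1$. The Hofer norm $\|\phi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ with $\phi^1_H=\phi$.

A function $\mu$ on a group is a \textbf{quasimorphism} if its \textbf{defect} $\sup|\mu(\phi\psi)-\mu(\phi)-\mu(\psi)|$ is finite. It is \textbf{homogeneous} if $\mu(\phi^n)=n\mu(\phi)$ for all $n\in\bZ$. The homogenization $\lim\mu(\phi^n)/n$ of a quasimorphism is a homogeneous quasimorphism at bounded distance from it. Homogeneous quasimorphisms are additive on commuting elements.

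To a function $\mu$ on $\Ham(\Sigma,\omega)$ we associate
\[
\zeta(H)=\mu(\phi^1_H)+\langle H\rangle .
\]
Adding a function $h(t)$ to $H$ adds $\int h$ to $\zeta$. Hence $\mu$ is stable if and only if $\zeta$ is \textbf{monotone}, meaning that $H\le K$ implies $\zeta(H)\le\zeta(K)$. Monotonicity passes to the homogenization, by applying it to $n$--fold concatenations.

\subsection{Two-forms on $S^1\times\Sigma$}

Except in \S\ref{sec:torus}, we assume $G\ge2$ and put $N=2G-2$. The group $\Symp_0(\Sigma,\omega)$ is then contractible, by Moser's theorem and \cite{EE}. Fix a metric on $\Sigma$ with area form $\omega$. Give $Y=(\bR/\bZ)_t\times\Sigma$ the product metric and the orientation $dt\wedge\omega$.

A \textbf{path datum} is a smooth family $\theta=\{\theta_t\}_{t\in[0,1]}$ of closed one-forms on $\Sigma$ which vanishes for $t$ near $0$ and $1$. The vector fields defined by $\omega(X_t,\cdot)=\theta_t$ generate an isotopy. Its endpoint $\phi_\theta$ has flux $\int_0^1[\theta_t]\,dt$. The reverse datum $\bar\theta_t=-\theta_{1-t}$ has endpoint $\phi_\theta^{-1}$. We call $\theta$ \textbf{admissible} if its flux is zero. In that case the closed form
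\[
\omega_\theta=\omega+\theta_t\wedge dt
\]
can be written as $\omega+da$. It vanishes nowhere, and its kernel is spanned by $\partial_t+X_t$. Define
\begin{equation}\label{eq:Q}
Q(\theta)=\frac12\int_Ya\wedge da=-\frac12\int_0^1p_t\cdot\dot p_t\,dt,\qquad p_t=\int_0^t[\theta_s]\,ds .
\end{equation}
To check the second equality, write $\int_0^1\theta_s\,ds=dF$ and take $a=F\,dt+t\,dF-\int_0^t\theta_s\,ds$. In particular, $Q$ vanishes on the Hamiltonian data $\theta=dH$.

\subsection{Seiberg--Witten Floer homology}

We follow the conventions of Kronheimer--Mrowka \cite{KM} and use $\bZ/2$ coefficients.

\subsubsection{The equations}

Let $\fs_\pm$ be the spin-c structure on $Y$ with $c_1(\fs_\pm)=\pm N[\omega]$. In the terminology of \cite{CPZ}, $\fs_+$ has degree $N$ and $\fs_-$ has degree $0$. We treat both at once and usually omit the sign. For a spin-c connection $B$, let $f_B$ be $i/2$ times the curvature of the induced connection on the determinant line. It is a real closed two-form whose integral over $\Sigma$ is $\varkappa=\pm\pi N$. Fix a connection $B_0$, pulled back from $\Sigma$, with $f_{B_0}=\varkappa\omega$. Write $B=B_0-ib$, so that $f_B=\varkappa\omega+db$.

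For admissible $\theta$ and $r>\pi N$, the \textbf{Chern--Simons--Dirac functional} is
\begin{equation}\label{eq:csd}
\fa_{r,\theta}(B,\Psi)=\frac12\int_Yb\wedge db-\int_Yb\wedge(r\omega_\theta-\varkappa\omega)+\frac12\int_Y\langle D_B\Psi,\Psi\rangle .
\end{equation}
Its critical points are the solutions of
\begin{equation}\label{eq:sw}
f_B=r\omega_\theta-\star q(\Psi),\qquad D_B\Psi=0,
\end{equation}
where $q(\Psi)(v)=\frac12\langle-i\cl(v)\Psi,\Psi\rangle$ and $\cl$ is Clifford multiplication. Since $r\ne\varkappa$, no solution is reducible. The solutions form a compact set modulo gauge.

After a small generic abstract perturbation there are finitely many solutions modulo gauge, and they generate the Floer complex. Continuation maps identify the homology groups for all $\theta$ with a single finite-dimensional vector space $V=V^\pm_r$.

\subsubsection{The normalized action}

Let $\gr(\fc)\in\bZ$ be the spectral flow from the extended Hessian at a nondegenerate solution $\fc$ to a fixed reference operator. Suppose a gauge transformation has degree $n$ along the circle factor of $Y$. It changes $\fa_{r,\theta}$ by $2\pi(r-\varkappa)n$ and $\gr$ by $Nn$, up to fixed signs. So for one of the two values $\lambda_r=\pm2\pi(r-\varkappa)/N$, the \textbf{normalized action}
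\[
\cA(\fc)=\fa_{r,\theta}(\fc)-\lambda_r\gr(\fc)
\]
is gauge invariant. This is the monotonicity used in \cite{CPZ}.

\subsubsection{Cobordism maps}\label{subsub:cob}

Let $S$ be a compact connected oriented surface with nonempty boundary. Each boundary circle is labelled incoming or outgoing and has a product collar of circumference $1$. Give $X=S\times\Sigma$ the product metric and the spin-c structure with first Chern class $\pm N[\omega]$. Let $\Omega$ be a closed two-form on $X$ which equals some $\omega_\theta$, with $\theta$ admissible, on each collar. The equations on $X$ are
\begin{equation}\label{eq:sw4}
-i\cl(f_A^+-r\Omega^+)=(\Phi\Phi^*)_0,\qquad D_A^+\Phi=0 .
\end{equation}
Attach cylindrical ends to $X$. By excision, the index of a solution is
\begin{equation}\label{eq:index}
\sum_{\rm in}\gr(\fc_i)-\sum_{\rm out}\gr(\fc_j)+n_S,
\end{equation}
where the $\fc_i$ and $\fc_j$ are its limits and $n_S$ is independent of $r$ and $\Omega$. By monotonicity and the energy identity \eqref{eq:energy} below, a bound on the index gives a bound on the energy. There are no reducibles on any end. The constructions of \cite[\S\S24--27, 29--30]{KM} therefore apply; see also \cite[\S2]{KM10} for disconnected ends and \cite{Chen} for non-exact perturbations on fibered cobordisms. We use the following facts.
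\begin{enumerate}
\item Counting perturbed solutions of index zero defines a chain map from the tensor product of the incoming complexes to that of the outgoing complexes. The induced map $Z(S):V^{\otimes p}\to V^{\otimes q}$ is independent of the metric, of $\Omega$, and of the perturbations.
\item The composite of two such maps is the sum of the maps of the glued cobordism, over all spin-c structures that restrict to the given ones. If the glued manifold is closed and has $b^+>1$, the summands are its Seiberg--Witten invariants modulo $2$.
\end{enumerate}

The pair of pants gives a product on $V$. A disk with outgoing boundary gives an element $1\in V$, and a disk with incoming boundary gives a functional $\epsilon:V\to\bZ/2$. A torus with one outgoing boundary circle gives an element $x\in V$.

\section{The quasimorphism in higher genus}

In this section we prove Theorem~\ref{thm:higher}. We use three analytic results which are proved in \S\ref{sec:estimates}, and the following proposition, which is proved in \S\ref{sec:nonvan}.

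\begin{prop}\label{prop:field}
The space $V$ is a commutative Frobenius algebra with unit $1$ and trace $\epsilon$. It contains an idempotent $e$ such that $\bF=eV$ is a field and $ex\ne0$.
\end{prop}

We fix such an idempotent $e=e^\pm_r$ for each $r$ and each sign. No compatibility between different values of $r$ is needed.

\subsection{Spectral invariants}

For $v\in V$ and admissible $\theta$, take the minimum, over cycles representing $v$, of the largest normalized action of a generator in the cycle. Define $\ell_r(v;\theta)$ to be the limit of this number as the abstract perturbation tends to zero. We set $\ell_r(0;\theta)=-\infty$. The next lemma plays the role of the max-min families of \cite{TaubesW,CPZ}.

\begin{lem}\label{lem:derivative}
Let $v\neq0$. The limit defining $\ell_r(v;\theta)$ exists. If $\theta^\tau$ is a smooth path of admissible data with $\partial_\tau\omega_{\theta^\tau}=d\nu_\tau$, then $\ell_r(v;\theta^\tau)$ is Lipschitz in $\tau$. For almost every $\tau$, there is a solution $(B,\Psi)$ of \eqref{eq:sw} for $\theta^\tau$ such that
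\[
\frac{d}{d\tau}\ell_r(v;\theta^\tau)=-r\int_Y\nu_\tau\wedge(f_B-\varkappa\omega).
\]
\end{lem}

\subsection{Estimates at finite $r$}

A \textbf{surface with strips} is a surface $S$ as in \S\ref{subsub:cob}, with finitely many disjoint flat rectangles $[0,L]_s\times I_t$ isometrically embedded in it. The two ends $\{0,L\}\times I$ of each rectangle are arcs of $\partial S$. Each rectangle comes with a fixed compact interval $I'$ in the interior of $I$.

A \textbf{strip form} is a two-form $\Omega$ on $S\times\Sigma$ which equals $\omega$ away from the strips and equals $\omega+\theta_t\wedge dt$ over each strip. Here $\theta$ is a path datum supported in $I'$, which may differ from strip to strip. These data need not be admissible, but we require that the total datum on each boundary circle is.

\begin{prop}\label{prop:action}
For each surface with strips $S$ there is a constant $\kappa_S$ with the following property. Let $r\ge\kappa_S$, let $\Omega$ be any strip form, and take the abstract perturbations sufficiently small. If $\bigotimes_{\rm out}\fc_j$ appears in the image of $\bigotimes_{\rm in}\fc_i$ under the chain map of $S$, then
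\[
\sum_{\rm out}\cA(\fc_j)\le\sum_{\rm in}\cA(\fc_i)+\kappa_Sr .
\]
\end{prop}

We apply this to finitely many surfaces. For $1\le j\le4$ let $I_j=[\frac{4j-3}{16},\frac{4j-1}{16}]$, and let $J=[\frac1{16},\frac{15}{16}]$. A \textbf{commutator datum} consists of two arbitrary path data supported in $I_1$ and $I_2$, followed by their reverses placed in $I_3$ and $I_4$ respectively. It is admissible, and its reverse is again a commutator datum.

For the rest of this subsection we write $\ell=\ell_r$. The notation $y\preceq z$ means that $y\le z+\kappa r$ for all $r\ge\kappa$, where $\kappa$ depends only on $\Sigma$ and its metric.

\begin{lem}\label{lem:ineq}
Let $v,w\in V$, and let $\theta$ be admissible and supported in $J$.
\begin{enumerate}
\item $\ell(vw;\theta)\preceq\ell(v;0)+\ell(w;\theta)$.
\item If $\theta'$ and $\theta''$ are admissible and are supported in two different intervals $I_j$, then $\ell(vw;\theta'+\theta'')\preceq\ell(v;\theta')+\ell(w;\theta'')$.
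\item If $\epsilon(vw)=1$, then $0\preceq\ell(v;\theta)+\ell(w;\bar\theta)$.
\item If $v\ne0$, there is $v'\in V$ with $\epsilon(vv')=1$ and $\ell(v;\theta)+\ell(v';\bar\theta)\preceq0$.
\item If $\theta$ is a commutator datum, then $\ell(x;\theta)\preceq0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Proposition~\ref{prop:action} to a pair of pants with one strip, which joins the copies of $J$ in the second input and in the output. For (2), use one strip from each input to the output. For (3), use a cylinder with two incoming ends and one strip. The two ends induce opposite orientations on the cross-section of the strip, so they carry $\theta$ and $\bar\theta$. For (5), build a torus with one boundary circle by attaching two strips to a disk, with ends on $I_1,I_3$ and on $I_2,I_4$.

For (4), use a cylinder with two outgoing ends and one strip. It gives a cycle $z$ in the tensor product of the complexes for $\theta$ and $\bar\theta$. This cycle represents the tensor dual to the pairing $\epsilon(vw)$, and each of its terms has total action at most $\kappa r$. If the perturbation is small, a cycle representing $v$ is not in the span of the boundaries and the generators of action less than $\ell(v;\theta)-1$. So there is a linear functional $\xi$ which vanishes on this span and takes the value $1$ on $v$. The class $v'$ of $(\xi\otimes\mathrm{id})z$ satisfies $\epsilon(vv')=1$ and $\ell(v';\bar\theta)\le\kappa r-\ell(v;\theta)+2$.
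\end{proof}

The proof of the next proposition adapts the algebraic argument of Entov--Polterovich \cite{EP03,EP08}.

\begin{prop}\label{prop:finite}
We have $|\ell(e;0)|\preceq0$, and $|\ell(e;\theta)|\preceq0$ for every commutator datum $\theta$. For $\theta',\theta''$ as in Lemma~\ref{lem:ineq}(2),
\[
|\ell(e;\theta'+\theta'')-\ell(e;\theta')-\ell(e;\theta'')|\preceq0 .
\]
\end{prop}

\begin{proof}
Numbers (1)--(5) refer to Lemma~\ref{lem:ineq}.

\textbf{Step 1:} We bound the invariants of the zero datum. Suppose $w$ is not nilpotent. By (1), $\ell(w^n;0)\le n(\ell(w;0)+\kappa r)$. For fixed $r$ the left side takes finitely many values, all finite. Letting $n\to\infty$ gives $0\preceq\ell(w;0)$.

Now let $0\ne v\in\bF$, and take $v'$ from (4) with $\theta=0$. Then $ev'\ne0$, so $v'$ is not nilpotent. Neither is $v$. Hence
\begin{equation}\label{eq:zero}
|\ell(v;0)|\preceq0\qquad(0\ne v\in\bF).
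\end{equation}

\textbf{Step 2:} We compare $e$ with other classes. If $ew\ne0$, there is $v\in\bF$ with $vw=e$. Also, $v=ve$ for every $v\in\bF$. So (1) and \eqref{eq:zero} give
\begin{equation}\label{eq:compare}
\ell(e;\theta)\preceq\ell(w;\theta)\quad\text{if }ew\ne0,\qquad\quad\ell(v;\theta)\preceq\ell(e;\theta)\quad\text{if }v\in\bF .
\end{equation}
Apply (4) to $e$, and use the first inequality in \eqref{eq:compare}. This gives $\ell(e;\theta)+\ell(e;\bar\theta)\preceq0$. By nondegeneracy there is $v\in\bF$ with $\epsilon(ev)=1$. Then (3) and the second inequality in \eqref{eq:compare} give the opposite bound. Thus
\begin{equation}\label{eq:dual}
|\ell(e;\theta)+\ell(e;\bar\theta)|\preceq0 .
\end{equation}

\textbf{Step 3:} By (2), $\ell(e;\theta'+\theta'')\preceq\ell(e;\theta')+\ell(e;\theta'')$. Since $ex\ne0$, (5) and \eqref{eq:compare} give $\ell(e;\theta)\preceq0$ for commutator data. Applying these two bounds to the reversed data and using \eqref{eq:dual} gives the matching lower bounds.
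\end{proof}

\subsection{The limit $r\to\infty$}

We now compare the two spin-c structures. Set
\[
u_r(\theta)=\frac{\ell_r(e^-_r;\theta)-\ell_r(e^+_r;\theta)}{2\pi Nr}.
\]
The difference of the curvatures of two solutions is asymptotically positive, in the following sense.

\begin{prop}\label{prop:positive}
Let $\theta$ be admissible, and let $\nu$ be a one-form on $Y$ with $\nu\wedge\omega_\theta\le0$. If $r$ is large and $(B_\pm,\Psi_\pm)$ solve \eqref{eq:sw} in the spin-c structures $\fs_\pm$, then
\[
\int_Y\nu\wedge(f_{B_+}-f_{B_-})\le Cr^{-1/2}\|\nu\|_{C^2}.
\]
The constant $C$ and the lower bound on $r$ are uniform for $\theta$ in a compact smooth family.
\end{prop}

\begin{prop}\label{prop:limit}
For each admissible $\theta$, the function $u_r(\theta)$ is bounded as $r\to\infty$. Let $u(\theta)$ be its limit along a fixed nonprincipal ultrafilter on the integers $r>\pi N$. Then $u(\theta)-Q(\theta)$ depends only on $\phi_\theta$, and the resulting function $\hat u$ on $\Ham(\Sigma,\omega)$ is stable.
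\end{prop}

\begin{proof}
\textbf{Step 1:} Let $\theta^\tau$, for $\tau\in[0,1]$, be a smooth path of admissible data. Suppose that $\partial_\tau\omega_{\theta^\tau}=d\nu_\tau$ for a smooth family $\nu_\tau$ with $\nu_\tau\wedge\omega_{\theta^\tau}\le0$. The two values of $\varkappa$ differ by $2\pi N$. So Lemma~\ref{lem:derivative} gives, for almost every $\tau$,
\[
\frac{d}{d\tau}u_r(\theta^\tau)=\frac1{2\pi N}\int_Y\nu_\tau\wedge(f_{B_+}-f_{B_-})-\int_Y\nu_\tau\wedge\omega .
\]
By Proposition~\ref{prop:positive},
\begin{equation}\label{eq:variation}
u_r(\theta^1)-u_r(\theta^0)\le-\int_0^1\!\!\int_Y\nu_\tau\wedge\omega\,d\tau+O(r^{-1/2}).
\end{equation}
Write $\omega_\theta=\omega+da$. Apply \eqref{eq:variation} to the linear path between $0$ and $\theta$, in both directions, with $\nu=\pm a-c\,dt$ for a large constant $c$. This bounds $u_r(\theta)-u_r(0)$. Proposition~\ref{prop:finite} bounds $u_r(0)$.

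\textbf{Step 2:} Suppose $\phi_{\theta^0}=\phi_{\theta^1}$. Since $\Symp_0(\Sigma,\omega)$ is simply connected, the two isotopies are joined by a smooth homotopy $\psi_{\tau,t}$ with fixed endpoints, which we take to be stationary near $t=0,1$. It defines admissible data $\theta^\tau$. The form $\omega_{\theta^\tau}$ is the pushforward of $\omega$ by $(t,p)\mapsto(t,\psi_{\tau,t}(p))$. The vertical vector field $W_\tau=(\partial_\tau\psi_{\tau,t})\circ\psi_{\tau,t}^{-1}$ vanishes near $t=0,1$, so it is defined on $Y$. Therefore $\partial_\tau\omega_{\theta^\tau}=d\nu_\tau$ with $\nu_\tau=-\omega_{\theta^\tau}(W_\tau,\cdot)$.

We have $\nu_\tau\wedge\omega_{\theta^\tau}=0$, so \eqref{eq:variation} applies in both directions. Writing $\omega_{\theta^\tau}=\omega+da_\tau$ with $\partial_\tau a_\tau=\nu_\tau$, we get
\[
u(\theta^1)-u(\theta^0)=-\int_0^1\!\!\int_Y\nu_\tau\wedge\omega\,d\tau=\int_0^1\!\!\int_Y\nu_\tau\wedge da_\tau\,d\tau=Q(\theta^1)-Q(\theta^0).
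\]

\textbf{Step 3:} Suppose $H\le K$. Apply \eqref{eq:variation} to the linear path from $dK$ to $dH$, with $\nu=(H-K)\,dt$. This gives $u(dH)+\langle H\rangle\le u(dK)+\langle K\rangle$. Since $Q$ vanishes on Hamiltonian data, $\hat u$ is stable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:higher}}

\textbf{Step 1:} We construct the quasimorphism. Any two Hamiltonian diffeomorphisms are generated by Hamiltonians supported in the time intervals $I_1$ and $I_2$, and the sum of these generates their composite. By Proposition~\ref{prop:finite}, applied to both spin-c structures, $\hat u$ is a quasimorphism. Let $\mu^0$ be its homogenization. It is stable by Proposition~\ref{prop:limit}.

\textbf{Step 2:} We prove \eqref{eq:formula} for $\mu^0$. Let $\theta$ be a commutator datum whose first two pieces have endpoints $\psi^{-1}$ and $\phi^{-1}$, so that $\phi_\theta=[\phi,\psi]$. The path $p_t$ in \eqref{eq:Q} goes around the parallelogram with successive sides $-\Flux(\psi)$ and $-\Flux(\phi)$. Hence
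\[
Q(\theta)=-\Flux(\psi)\cdot\Flux(\phi)=\Flux(\phi)\cdot\Flux(\psi).
\]
By Proposition~\ref{prop:finite}, $|u(\theta)|$ is bounded independently of $\phi$ and $\psi$. The formula follows, since $\hat u=u-Q$ and $\mu^0-\hat u$ is bounded.

\textbf{Step 3:} We prove the Calabi property for an annulus $A$ with nonseparating core. Choose coordinates $(\vartheta,y)\in\bR/\bZ\times(-5\delta,L+5\delta)$ on a larger annulus, with $\omega=d\vartheta\wedge dy$ and $A=\{0\le y\le L\}$. The core is nonzero in homology, so $d\vartheta$ extends to a closed one-form $\eta$ on $\Sigma$. Let $\psi$ be the time-one map generated by $-\delta\eta$. It translates $y$ by $\delta$ on the region $-3\delta\le y\le L+3\delta$.

Choose a nondecreasing function $k(y)$ whose derivative is supported in $[-2\delta,L+\delta]$ and is positive on $[-\delta,L]$. Let $\phi$ be the shear generated by the closed form $k'(y)\,dy$. The function
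\[
F=k(y)-k(y-\delta)
\]
extends by zero to $\Sigma$, is nonnegative, and is positive on $A$. For every $n\in\bZ$,
\[
[\phi^n,\psi]=\phi^1_{nF},\qquad\Flux(\phi^n)\cdot\Flux(\psi)=n\delta\int k'\,dy=\langle nF\rangle .
\]
Let $\zeta$ be associated to $\mu^0$. By Step 2, $\zeta(nF)$ is bounded in $n$, so it vanishes by homogeneity. Any $H$ supported in $A$ lies between $-nF$ and $nF$ for some $n$. Monotonicity now gives $\zeta(H)=0$. Every embedded closed disk lies in such an annulus, so the same holds for disks.

\textbf{Step 4:} To include separating annuli, we pass to a cover. Let $\pi:\widetilde\Sigma\to\Sigma$ be the cover with deck group $H_1(\Sigma;\bZ/2)$. Let $m$ be its degree, and give $\widetilde\Sigma$ the area form $\pi^*\omega/m$. Lifting isotopies defines a homomorphism $\phi\mapsto\tilde\phi$ on $\Symp_0(\Sigma,\omega)$. Apply Steps 1--3 to $\widetilde\Sigma$ and set $\mu(\phi)=m\,\mu^0(\tilde\phi)$. A Hamiltonian $H$ lifts to $\pi^*H/m$, and a flux $p$ lifts to $\pi^*p/m$. Hence $\mu$ is stable and satisfies \eqref{eq:formula}.

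Every component of the preimage of an essential simple closed curve is nonseparating. For a nonseparating curve this follows by pushing forward its homology class. For a separating curve, the dual graph of the preimage is complete bipartite with at least four vertices on each side, so no edge disconnects it. Thus, if $H$ is supported in a disk or an essential annulus, the lift of $\phi^1_H$ is a product of commuting maps to which Step 3 applies. An inessential annulus lies in a disk. This proves the theorem. \qed

\begin{proof}[Proof of Corollary~\ref{cor:flux}]
The commutator $[\phi^n,\psi]$ is a product of $n$ conjugates of $[\phi,\psi]$ by powers of $\phi$. The Hofer norm is invariant under conjugation by symplectomorphisms, so
\[
n\big\|[\phi,\psi]\big\|\ge\big\|[\phi^n,\psi]\big\|\ge|\mu([\phi^n,\psi])|\ge n|\Flux(\phi)\cdot\Flux(\psi)|-C .
\]
Divide by $n$ and let $n\to\infty$. For sharpness, take $0\le k'\le1$ in Step 3, with $k'=1$ on $[-\delta,L]$. The norm of the commutator is then at most $\delta$, and the cup product is at least $\delta L$. The area $L$ can be taken arbitrarily close to $1$.
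\end{proof}

\section{Non-vanishing}\label{sec:nonvan}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
\textbf{Step 1:} If $S$ is planar with nonempty boundary, then $H^2(S\times\Sigma;\bZ)$ injects into $H^2(\partial S\times\Sigma;\bZ)$. So only one spin-c structure appears when the composition law is applied to such an $S$. The axioms of a commutative Frobenius algebra each compare two decompositions of a planar surface, and therefore hold for $V$.

Let $\{v_i\}$ and $\{v_i^*\}$ be dual bases for the pairing $\epsilon(vw)$, and put $E=\sum v_iv_i^*$. The coproduct followed by the product is multiplication by $E$.

\textbf{Step 2:} We claim that $\epsilon(E^2x)=1$. Cut a closed surface $C$ of genus three into a torus with one boundary circle, four pairs of pants, and a disk. By the composition law, $\epsilon(E^2x)$ is the sum of the Seiberg--Witten invariants of $C\times\Sigma$ over the spin-c structures whose first Chern class restricts to $\pm N[\omega]$ over each piece. Here the sign is the one fixed in the definition of $V$.

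The manifold $C\times\Sigma$ is a minimal surface of general type with $b^+>1$. The only spin-c structures on such a surface with nonzero invariant are the canonical one and its conjugate, and both invariants are odd \cite{Witten}, \cite[Theorem 7.4.1]{Morgan}. Over each piece, their first Chern classes restrict to $-N[\omega]$ and $N[\omega]$ respectively. Exactly one of them contributes to the sum, which proves the claim.

\textbf{Step 3:} We use an observation of Abrams \cite{Abrams}. For any $w\in V$, the trace of multiplication by $w$ is $\sum\epsilon(wv_iv_i^*)=\epsilon(wE)$. If $w$ is nilpotent, then so is $vw$ for every $v$. Thus $\epsilon(vwE)=0$ for all $v$, and $wE=0$.

Write $V$ as a product of local algebras. In each factor, the component of $E$ is either nilpotent or invertible. In the first case its square is zero. In the second case the factor has no nonzero nilpotent elements, so it is a field. Since $E^2x\ne0$, there is a factor of the second kind in which $x$ has nonzero component. Let $e$ be its unit.
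\end{proof}

\section{The torus}\label{sec:torus}

\subsection{Link quasimorphisms on large spheres}

A \textbf{monotone link} in $S^2$ is a union of $m$ disjoint circles $L_1,\dots,L_m$ whose $m+1$ complementary regions have equal area. We use the following theorem of Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith.

\begin{thm}[{\cite[Theorem 1.13 and \S7]{CGHMSS}}]\label{thm:link}
For each $m\ge1$ there is a stable homogeneous quasimorphism, of defect at most $2/m$, on the Hamiltonian group of the sphere of area $1$. Its associated function $\zeta$ satisfies, for every monotone link with $m$ components,
\begin{equation}\label{eq:control}
\frac1m\sum_i\int_0^1\min_{L_i}K_t\,dt\le\zeta(K)\le\frac1m\sum_i\int_0^1\max_{L_i}K_t\,dt .
\end{equation}
\end{thm}

Fix $b\in(0,1]$. Let $D_m\subset\bR^2$ be the round open disk of area $A_m=(m+1)b$, and identify it with a sphere of area $A_m$ minus a point. We consider Hamiltonians $K$ on $D_m$ which depend only on $t$ near $\partial D_m$. Put $\zeta_m(K)=A_m\zeta(K/A_m)$, where $\zeta$ is computed for the area form divided by $A_m$. Then $\zeta_m$ is monotone and satisfies \eqref{eq:control}. After subtracting the average value of $K$, it becomes a homogeneous quasimorphism of $\phi^1_K$. Its defect is at most $2A_m/m$, which tends to $2b$.

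We say that a statement about a sequence of Hamiltonians on the disks $D_m$ holds \textbf{in the bulk} if it holds at distance more than $w$ from $\partial D_m$, for some $w$ independent of $m$.

\begin{lem}\label{lem:bulk}
Let $K_m$ and $K_m'$ be uniformly bounded sequences of Hamiltonians.
\begin{enumerate}
\item If $K_m=0$ in the bulk, then $\zeta_m(K_m)\to0$.
\item If $K_m=K_m'$ in the bulk and both have uniformly bounded gradients, then $\zeta_m(K_m)-\zeta_m(K_m')\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
The concentric circles enclosing areas $b,2b,\dots,mb$ form a monotone link. A collar of fixed width has area $O(\sqrt m)$, so it meets $O(\sqrt m)$ of them. Then (1) follows from \eqref{eq:control}.

For (2), write $\phi^t_{K_m'}=\phi^t_{K_m}\phi^t_{K_m''}$, where $K_m''=(K_m'-K_m)\circ\phi^t_{K_m}$. The flows have bounded speed, so $K_m''$ vanishes in the bulk. By (1) and the defect bound,
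\[
\limsup_{m\to\infty}|\zeta_m(K_m)-\zeta_m(K_m')|\le2b .
\]
The same holds for the $n$--fold concatenations of $K_m$ and $K_m'$, for any fixed $n$. By homogeneity we may replace $2b$ by $2b/n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}

\textbf{Step 1:} We define the invariant. Identify $T^2$ with $\bR^2/\bZ^2$. Choose $\chi_m:D_m\to[0,1]$, with compact support and uniformly bounded gradient, equal to $1$ at distance at least $1$ from $\partial D_m$. For a Hamiltonian $H$ on $T^2$ with lift $\widetilde H$ to $\bR^2$, set
\[
\zeta^b(H)=\lim_m\zeta_m(\chi_m\widetilde H).
\]
The sequence is bounded by $\max|H|$, and the limit is taken along a fixed nonprincipal ultrafilter. The assignment $H\mapsto\chi_m\widetilde H$ preserves inequalities and commutes with concatenation and reversal. So $\zeta^b$ is monotone, is homogeneous under concatenation and reversal, and is additive under concatenation up to an error of $2b$. By Lemma~\ref{lem:bulk}(2), adding a function $h(t)$ to $H$ adds $\int h$ to $\zeta^b(H)$.

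\textbf{Step 2:} We show that $\zeta^b(H)-\langle H\rangle$ depends only on $\phi^1_H$. By Step 1 we may restrict to Hamiltonians which have mean zero at each time. Recall that for a smooth family $H^\tau$, the path $\tau\mapsto\phi^1_{H^\tau}$ is generated by
\begin{equation}\label{eq:generator}
K_\tau=\int_0^1(\partial_\tau H^\tau_t)\circ\phi^t_{H^\tau}\circ(\phi^1_{H^\tau})^{-1}\,dt .
\end{equation}

Suppose first that $\phi^1_H$ is the identity. The group $\Ham(T^2,\omega)$ is simply connected \cite[\S7.2]{Pol}. So there is a family $H^\tau$ from $0$ to $H$, each member of which generates a loop and has mean zero at each time. The function \eqref{eq:generator} is then constant on $T^2$ and has mean zero, so it vanishes.

Now apply \eqref{eq:generator} to the family $\chi_m\widetilde H^\tau$, and call the result $K_m$. It is uniformly bounded. It vanishes in the bulk, because the flows have bounded speed and agree with the lifted flows where $\chi_m=1$. It has the same time-one map and the same total integral as $\chi_m\widetilde H$. Thus $\zeta_m(\chi_m\widetilde H)=\zeta_m(K_m)$, which tends to zero by Lemma~\ref{lem:bulk}(1).

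In general, suppose $\phi^1_H=\phi^1_{H'}$. Concatenating $n$ copies of $H$ with $n$ reversed copies of $H'$ gives a loop. Hence $n|\zeta^b(H)-\zeta^b(H')|\le2b$ for all $n$, and the claim follows. Therefore $\mu_b(\phi^1_H)=\zeta^b(H)-\langle H\rangle$ defines a stable homogeneous quasimorphism of defect at most $2b$.

\textbf{Step 3:} We compute $\mu_b$ when $H$ is supported in a disk $D$. There are $(1+o(1))mb$ lifts of $D$ contained in $\{\chi_m=1\}$. Let $H^i$ be the corresponding lifts of $H$. Their flows commute, so Lemma~\ref{lem:bulk}(2) gives
\[
\zeta_m(\chi_m\widetilde H)=\sum_i\zeta_m(H^i)+o(1).
\]
If $D$ has area less than $b$, each lift is disjoint from some monotone link. Then $\zeta_m(H^i)=0$ by \eqref{eq:control}, which proves the Calabi property.

Suppose instead that $H$ is as in Example~\ref{ex:radial}. For each $i$, use a link of nested circles enclosing areas $b,2b,\dots,mb$. Take those that fit in the $i$th lift of $D$ to be level sets of $|z|$, and the others to lie outside it. Then $\zeta_m(H^i)=\frac1m\sum_jh(jb)$, which proves the formula in the example.

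\textbf{Step 4:} Suppose a finite sum $\sum c_b\mu_b$ vanishes. By Example~\ref{ex:radial}, the measure $\sum_bc_b\big(b\sum_j\delta_{jb}-ds\big)$ vanishes on $(0,1)$. The smallest $b<1$ with $c_b\ne0$ would give it an atom. So $c_b=0$ for all $b<1$, and then $c_1=0$.

Finally, Entov--Polterovich--Py \cite{EPP} proved that a homogeneous quasimorphism on the Hamiltonian group of a closed surface is $C^0$--continuous if it vanishes on all maps supported in disks of sufficiently small area. By Step 3, this applies to $\mu_b-\mu_1$. \qed

\medskip

Theorem~\ref{thm:main} now follows by taking the quasimorphism of Theorem~\ref{thm:higher} when $G\ge2$, and $\mu_1$ when $G=1$.

\section{Supporting estimates}\label{sec:estimates}

\subsection{The energy identity}

Let $X$ and $\Omega$ be as in \S\ref{subsub:cob}. Write $R_X=R_S+R_\Sigma$ for the scalar curvature. The energy density of a configuration $(A,\Phi)$ is
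\[
\fe_\Omega=|f_A-r\Omega|^2+|\nabla_A\Phi|^2+\tfrac14|\Phi|^4+\tfrac14R_X|\Phi|^2-r\langle i\cl(\Omega)\Phi,\Phi\rangle .
\]
By the Weitzenb\"ock formula, as in \cite[\S4.5 and \S29]{KM}, a solution of \eqref{eq:sw4} satisfies
\[
\int_X\fe_\Omega=-\int_X(f_A-r\Omega)^2-\int_{\partial X}\langle\Phi,D_B\Phi\rangle .
\]
Substitute $f_A=\varkappa\omega+db$ and apply Stokes' theorem. The result is
\begin{equation}\label{eq:energy}
\int_X\fe_\Omega=2\sum_{\rm in}\fa-2\sum_{\rm out}\fa-\int_X(r\Omega-\varkappa\omega)^2+c_S(r-\varkappa),
\end{equation}
where $\fa$ is evaluated on the boundary values. The last term appears because the base connection on $X$ may differ from $B_0$ on the boundary by multiples of $i\,dt$. The constant $c_S$ depends only on $S$, and it vanishes for a product cobordism.

\subsection{Surfaces with strips}

\begin{lem}\label{lem:energy}
For each surface with strips $S$ there is a constant $\kappa$ such that $\int_X\fe_\Omega\ge-\kappa r$ for all $r\ge\kappa$, all strip forms $\Omega$, and all configurations $(A,\Phi)$.
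\end{lem}

\begin{proof}
Throughout, $\kappa$ denotes a constant independent of $r$, $\Omega$ and $(A,\Phi)$. Fix a smooth function $\varphi:S\to[0,1]$ which equals $1$ outside the strips. On each strip we take it to be a function of $t$ that vanishes on $I'$. Then $\Omega=\omega$ wherever $\varphi\ne0$.

\textbf{Step 1:} Consider a fiber $\Sigma$ over a point where $\varphi\ne0$. Write $\Phi=(\alpha,\beta)$ according to the $\pm1$ eigenspaces of $i\cl(\omega)$, and put $\sigma=|\alpha|^2-|\beta|^2$. Write the restriction of $f_A$ to the fiber as $f\omega$. The Dirac operator $D_\Sigma$ of the fiber interchanges the two eigenspaces, and its Weitzenb\"ock formula is
\begin{equation}\label{eq:fiber}
\int_\Sigma|D_\Sigma\Phi|^2=\int_\Sigma|\nabla^\Sigma_A\Phi|^2+\tfrac14R_\Sigma|\Phi|^2-f\sigma .
\end{equation}
Define
\[
h=f-r+\tfrac12\sigma,\qquad P=\int_\Sigma|D_\Sigma\Phi|^2+h^2+|\alpha|^2|\beta|^2,\qquad M=\int_\Sigma|\Phi|^2 .
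\]
In $\fe_\Omega$, discard the components of $f_A$ and $\nabla_A\Phi$ that involve directions along $S$. Using \eqref{eq:fiber} and $|\Phi|^4=\sigma^2+4|\alpha|^2|\beta|^2$, we obtain
\begin{equation}\label{eq:step1}
\int_\Sigma\fe_\Omega\ge P+\tfrac14R_SM .
\end{equation}

\textbf{Step 2:} We bound $M$ in terms of $P$. Apply \eqref{eq:fiber} to $(0,\beta)$ and substitute $f=h+r-\frac12\sigma$. For $r\ge\max|R_\Sigma|$ this gives
\[
\tfrac12\int_\Sigma|\beta|^4\le\int_\Sigma|D_\Sigma\beta|^2+\tfrac12|\alpha|^2|\beta|^2+|h||\beta|^2\le P+\tfrac14\int_\Sigma|\beta|^4 .
\]
Hence $\int_\Sigma|\beta|^2\le2\sqrt P$. Since $\int_\Sigma f=\varkappa$, we also have $\int_\Sigma\sigma=2(r-\varkappa)+2\int_\Sigma h$. Therefore, for large $r$,
\begin{equation}\label{eq:step2}
M=\int_\Sigma\sigma+2\int_\Sigma|\beta|^2\le3r+6\sqrt P .
\end{equation}

\textbf{Step 3:} Consider a slice $\{s\}\times I\times\Sigma$ of a strip, and put $\chi=1-\varphi^4$. Let $f'$ be the restriction of $f_A$ to the slice. Let $D=\cl(dt)\nabla_t+D_\Sigma$ be the Dirac operator of the slice. Pair the Weitzenb\"ock formula for $D$ with $\chi\Phi$ and integrate by parts. The two terms containing $\chi'\langle\nabla_t\Phi,\Phi\rangle$ cancel. Since $\Omega$ has no $ds$ component, discarding the $ds$ components of $f_A$ and $\nabla_A\Phi$ gives
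\[
\int\chi\,\fe_\Omega\ge\int\chi\big(|D\Phi|^2+|f'-r\Omega+\star q(\Phi)|^2\big)+\int\chi'\,\mathrm{Re}\langle D_\Sigma\Phi,\cl(dt)\Phi\rangle .
\]
The first integral on the right is nonnegative, and it is the only one that involves $\Omega$. Since $|\chi'|\le\kappa\varphi^3$, the second is at least $-\kappa\int_I\varphi^3\sqrt{PM}\,dt$.

\textbf{Step 4:} Write $\fe_\Omega=\varphi^4\fe_\Omega+\chi\fe_\Omega$. By \eqref{eq:step1}, Step 3, Young's inequality and \eqref{eq:step2},
\begin{align*}
\int_X\fe_\Omega&\ge\int_S\varphi^4P-\kappa\varphi^4M-\kappa\varphi^3\sqrt{PM}\ \ge\int_S\tfrac12\varphi^4P-\kappa\varphi^2M\\
&\ge\int_S\tfrac12\varphi^4P-\kappa\varphi^2\sqrt P-\kappa r\ \ge-\kappa r .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:action}]
For a strip form, $(r\Omega-\varkappa\omega)^2$ vanishes pointwise. On the cylindrical ends a solution is a downward gradient flow line of $\fa$. So \eqref{eq:energy} and Lemma~\ref{lem:energy} show that the limits of any unperturbed solution, possibly broken, satisfy
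\[
\sum_{\rm out}\fa(\fc_j)\le\sum_{\rm in}\fa(\fc_i)+\kappa r .
\]
Fix $r$ and $\Omega$, and let the abstract perturbations tend to zero. The perturbed solutions of index zero have bounded energy, so every sequence of them has a subsequence converging to a broken unperturbed solution. Hence, for small perturbations, they satisfy the same inequality with $\kappa$ increased by $1$. By \eqref{eq:index}, replacing $\fa$ by $\cA$ changes the inequality by $\lambda_rn_S$, and $|\lambda_r|\le\kappa r$.
\end{proof}

\subsection{Variation of the spectral invariants}

\begin{proof}[Proof of Lemma~\ref{lem:derivative}]
In this proof $r$ is fixed, and constants may depend on $r$ and on the path $\theta^\tau$. Write $\ell(\tau)=\ell_r(v;\theta^\tau)$ and $\fa_\tau=\fa_{r,\theta^\tau}$.

\textbf{Step 1:} We prove existence and the Lipschitz bound. Let $\delta=|\tau'-\tau|$ be small, and put $a=\int_\tau^{\tau'}\nu$. On $X=[0,1]\times Y$ take $\Omega=\omega_{\theta^\tau}+d(\chi(s)a)$, where $\chi$ goes from $0$ to $1$. For the product form $\Omega_0=\omega_{\theta^\tau}$, completing the square on each slice gives $\int_X\fe_{\Omega_0}\ge0$. We also have the pointwise bound
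\[
|\fe_\Omega-\fe_{\Omega_0}|\le C\delta(|f_A|^2+|\Phi|^4+1)\le C'\delta(\fe_{\Omega_0}+C').
\]
Thus $\int_X\fe_\Omega\ge-C\delta$. Moreover $\int_X(r\Omega-\varkappa\omega)^2=O(\delta)$, and continuation maps preserve $\gr$. By \eqref{eq:energy} and the compactness argument above, the continuation map raises $\cA$ by at most $C\delta+o(1)$ as the perturbations tend to zero. Taking $\delta=0$ shows that the limit defining $\ell$ exists. Exchanging $\tau$ and $\tau'$ gives $|\ell(\tau')-\ell(\tau)|\le C\delta$.

\textbf{Step 2:} We compute the derivative. By compactness, for each $\tau$ there is a solution $\fc$ of \eqref{eq:sw} with $\ell(\tau)\in\fa_\tau(\fc)+\lambda_r\bZ$. Suppose $\ell$ is differentiable at $\tau$. Choose $\tau_n\to\tau$ and corresponding solutions $\fc_n$. Gauge transformations change $\fa$ by elements of $\lambda_r\bZ$. So, after passing to a subsequence, we may assume that the $\fc_n$ lie in the slice $d^*b=0$ and converge smoothly to a solution $\fc=(B,\Psi)$ for $\theta^\tau$. Since $\ell$ is continuous, for large $n$ we have
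\[
\ell(\tau_n)-\ell(\tau)=\big(\fa_{\tau_n}(\fc_n)-\fa_\tau(\fc_n)\big)+\big(\fa_\tau(\fc_n)-\fa_\tau(\fc)\big).
\]

On the slice, $\fa_\tau$ is a polynomial functional whose Hessian is Fredholm of index zero from $L^2_1$ to $L^2$. The {\L}ojasiewicz--Simon inequality \cite{Simon,FM} therefore gives $\gamma>0$ such that
\[
|\fa_\tau(\fc_n)-\fa_\tau(\fc)|\le C\|\nabla\fa_\tau(\fc_n)\|_{L^2}^{1+\gamma}.
\]
As $\fc_n$ is critical for $\fa_{\tau_n}$, the right side is $O(|\tau_n-\tau|^{1+\gamma})$. Hence, by \eqref{eq:csd},
\[
\ell'(\tau)=(\partial_\tau\fa_\tau)(\fc)=-r\int_Yb\wedge d\nu_\tau=-r\int_Y\nu_\tau\wedge(f_B-\varkappa\omega).\qedhere
\]
\end{proof}

\subsection{Curvature of solutions for large $r$}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Constants in this proof depend on finitely many derivatives of $\theta$, but not on $r$ or the solution.

\textbf{Step 1:} We put the equations in the form studied by Taubes. The equations \eqref{eq:sw} are unchanged if the metric is multiplied by a positive function $\rho$ and the spinor by $\rho^{-1/2}$. So we may assume $|\omega_\theta|=1$. Put $\lambda=\star\omega_\theta$. The $\pm i$ eigenspaces of $\cl(\lambda)$ split the spinor bundle as $L\oplus(L\otimes\ker\lambda)$. Write $\Psi=\sqrt{2r}\,(\alpha,\beta)$.

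Since $d^*\lambda=0$, there is a unique spin-c connection on $\mathbb{C}\oplus\ker\lambda$ for which $(1,0)$ solves the Dirac equation. Let $f_0$ be its curvature form, normalized as before. It depends only on $\theta$, and $\int_\Sigma f_0=-\pi N$. A spin-c connection $B$ now corresponds to a connection $\nabla$ on $L$ with curvature $-iF$, where $F=f_B-f_0$. The Dirac equation implies
\begin{equation}\label{eq:dirac}
|\nabla\alpha-\partial\alpha|\le C(|\nabla\beta|+|\beta|),
\end{equation}
where $\partial\alpha$ is the complex-linear part of $\nabla\alpha$ along $\ker\lambda$.

\textbf{Step 2:} We collect a priori bounds. The maximum principle gives
\[
|\alpha|^2\le1+Cr^{-1},\qquad|\beta|^2\le Cr^{-1}\big|1-|\alpha|^2\big|+Cr^{-2};
\]
see \cite[Lemma 3.1]{TaubesU}. These two estimates do not use the exactness assumption made in that paper. Put $w=r\big|1-|\alpha|^2\big|+1$. Then $w\le Cr$, $r(1-|\alpha|^2)=w+O(1)$ and $r|\beta|\le C\sqrt w$. The first equation in \eqref{eq:sw} becomes
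\begin{equation}\label{eq:F}
f_B=w\,\omega_\theta+O(\sqrt w).
\end{equation}
We have $dt\wedge\omega_\theta>0$ and $\int_Ydt\wedge f_B=\varkappa$. Hence $\int_Yw\le C+C\int_Y\sqrt w$, and so $\int_Yw\le C$.

Integrating the Weitzenb\"ock formula against $(\alpha,\beta)$ now gives $\|\nabla\alpha\|_{L^2}\le C$. Integrating it against $(0,\beta)$ gives
\[
\int_Y|\nabla\beta|^2+r|\beta|^2\le C\int_Y|\beta|\big(1+|\nabla\alpha|+|\nabla\beta|\big).
\]
Therefore
\begin{equation}\label{eq:beta}
\|\nabla\beta\|_{L^2}+\|\beta\|_{L^2}\le Cr^{-1/2}.
\end{equation}

\textbf{Step 3:} We claim that there is a function $\varrho\ge0$ such that, for every one-form $\eta$,
\begin{equation}\label{eq:weak}
\Big|\int_Y\eta\wedge(F-\varrho\,\omega_\theta)\Big|\le Cr^{-1/2}\|\eta\|_{C^2}.
\end{equation}
Put $j=\im(\bar\alpha\nabla\alpha)$. Differentiating gives
\[
F+dj=(1-|\alpha|^2)F+\im(\overline{\nabla\alpha}\wedge\nabla\alpha).
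\]
By \eqref{eq:F}, the first term on the right is $r^{-1}w^2\omega_\theta+O(r^{-1}w^{3/2})$. The error has $L^1$ norm $O(r^{-1/2})$. By \eqref{eq:dirac} and \eqref{eq:beta}, the second term is within $O(r^{-1/2})$ in $L^1$ of $\im(\overline{\partial\alpha}\wedge\partial\alpha)$, which is a nonnegative multiple of $\omega_\theta$.

It remains to estimate $dj$. The imaginary part of the $(1,0)$--form $\bar\alpha\,\partial\alpha$ is obtained from its real part by a quarter turn in $\ker\lambda$. So \eqref{eq:dirac} gives
\[
j=\tfrac12\star(\lambda\wedge d|\alpha|^2)+O(|\nabla\beta|+|\beta|).
\]
Integrating by parts twice, we get
\[
\Big|\int_Y\eta\wedge dj\Big|\le C\|\eta\|_{C^2}\Big(\big\|1-|\alpha|^2\big\|_{L^1}+r^{-1/2}\Big)\le Cr^{-1/2}\|\eta\|_{C^2}.
\]
This proves \eqref{eq:weak}.

\textbf{Step 4:} Apply Step 3 to both solutions, obtaining $F_\pm$ and $\varrho_\pm$. The form $f_0$ is the same for both, so $f_{B_+}-f_{B_-}=F_+-F_-$. Since $\int_Ydt\wedge F_-=0$, taking $\eta=dt$ in \eqref{eq:weak} shows that $\|\varrho_-\|_{L^1}\le Cr^{-1/2}$. Taking $\eta=\nu$ then gives
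\[
\int_Y\nu\wedge(f_{B_+}-f_{B_-})\le\int_Y\varrho_+\,\nu\wedge\omega_\theta+Cr^{-1/2}\|\nu\|_{C^2}\le Cr^{-1/2}\|\nu\|_{C^2}.\qedhere
\]
\end{proof}

\end{document}
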